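\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Cat}{\mathcal{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KB}{\mathcal{K}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Sk}{\operatorname{Sk}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\Theorem}{{\bf Theorem.}\ }
\newcommand{\Coro}{{\bf Corollary.}\ }
\newcommand{\Lemma}{{\bf Lemma.}\ }
\newcommand{\Rem}{{\bf Remark.}\ }

\begin{document}
\title[Non-vanishing of generic skein modules]{Quantum invariants at roots of unity and the non-vanishing of generic skein modules.}
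\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the skein module of a compact oriented $3$-manifold, taken over the field of rational functions in the quantum parameter, is never zero. This holds for every simple Lie algebra, and in particular for the Kauffman bracket. The proof takes place at roots of unity: a closed $3$-manifold contains finitely many colored graphs whose Witten--Reshetikhin--Turaev invariants do not vanish simultaneously at any large level. We also treat the Kauffman bracket at complex values of the parameter.
\end{abstract}
\maketitle

\section{Introduction.}

\subsection{Summary.}

\subsubsection{}
Let $M$ be an oriented $3$-manifold and $\g$ a simple Lie algebra. The generic skein module $\Sk(M)$ is spanned, over the field of rational functions in the quantum parameter, by ribbon graphs in $M$ colored with representations of $U_q(\g)$. For $\g=\mathfrak{sl}_2$ it is the Kauffman bracket skein module. Gunningham, Jordan and Safronov, \cite{GJS23}, proved Witten's conjecture that $\Sk(M)$ is finite dimensional when $M$ is closed. Whether the dimension can be zero has, as far as we know, remained open even for $\mathfrak{sl}_2$; see \cite{DKS25}.

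We show that $\Sk(M)\neq 0$ for every compact oriented $M$ and every $\g$, Corollary \ref{generic}. This is deduced from a statement at roots of unity, Theorem \ref{main}: a closed $M$ contains a finite set of colored graphs such that, at each sufficiently large level, one of them has a non-zero Witten--Reshetikhin--Turaev invariant. In Section \ref{applications} we draw the consequences for the Kauffman bracket, including its specializations to complex numbers.

\subsubsection{}
The best general result known to us is due to Detcherry, Kalfagianni and Sikora, \cite{DKS25}, who proved non-vanishing for $\mathfrak{sl}_2$ when $M$ is a rational homology sphere. For positive first Betti number it was known for particular families, such as $S^1\times S^2$, \cite{HP95}, the $3$-torus, \cite{Gi18}, products of a surface with a circle, \cite{GM19}, and torus bundles, \cite{Ki23}.

We use the evaluation map of Gilmer and Masbaum, \cite{GM19}, which records the invariants of a skein at almost all levels. To apply it one needs a \emph{fixed} graph whose invariant is non-zero at infinitely many levels. At each single level some graph has a non-zero invariant, for formal reasons, but it might grow with the level. The difficulty is real. The integral Kauffman bracket module of $S^1\times S^2$ is $\Z[A^{\pm1}]\oplus\bigoplus_{i\geq1}\Z[A^{\pm1}]/(1-A^{2i+4})$, \cite{HP95}, so it has torsion at every root of unity.

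\subsubsection{}
Our plan is taken from Backelin and Kremnizer, \cite{BK11}. They compute global quantum differential operators first at roots of unity, where classical geometry is available, and then reach generic $q$ through an integral form, generic flatness and the Zariski density of the roots of unity.

Here the classical geometry is that of representations of a free group in a compact Lie group. Since the trivial representation extends over $M$, we find at level $r$ a graph with non-zero invariant and with colors of size $o(r)$. Generic flatness does not apply to skein modules, as the example above shows. Its place is taken by recurrence relations, defined over $\C[t^{\pm1}]$, whose leading coefficients remain non-zero at level $r$ for large colors of size up to a fixed multiple of $r$. They bring the colors down from $o(r)$ to a bounded range.

Several ingredients are borrowed. The classical limit in Step a) of the proof goes back, for $\mathfrak{sl}_2$, to \cite{BFK03, MN08}. The recurrences come from the $q$-holonomicity theorem of Garoufalidis and L\^e, \cite{GL05}. Lemma \ref{bfunction} is a version of the $q$-analogue of Bernstein's polynomial, cf.\ \cite{Sa93}. Relations that lower the complexity of a skein were used by Belletti and Detcherry, \cite{BD25}, to give an effective proof of finiteness.

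\subsection{Preliminaries.}

\subsubsection{}
Let $\Lambda\supset\Lambda_+$ be the weights and the dominant weights of $\g$. Let $W$ be the Weyl group, $\rho$ the half sum of the positive roots and $\theta$ the highest root. We normalize the invariant form so that short roots have square length $2$, and write $(\theta,\theta)=2\mathsf m$. Fix an integer $D>0$ with $D(\Lambda,\Lambda)\subset\Z$. Put $\A=\C[t^{\pm1}]$, $\F=\C(t)$ and $q=t^D$.

Let $\Cat$ be the ribbon category of finite dimensional type $1$ modules for $U_q(\g)$ over $\F$. Its simple objects are the $V_\lambda$, $\lambda\in\Lambda_+$. A \emph{graph} is a ribbon graph whose edges are colored by the $V_\lambda$ and whose coupons are colored by morphisms. The skein module $\Sk(M)$ is the $\F$-span of the isotopy classes of graphs in $M$, modulo all relations that hold in a ball under the Reshetikhin--Turaev functor, \cite{GJS23}. Working over $\Q(t)$ would give the same dimension.

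\subsubsection{}\label{level}
Let $r$ be an integer greater than the dual Coxeter number. Put
$$\zeta_r=\exp(\pi i/D\mathsf m r),\qquad C_r=\{\lambda\in\Lambda_+;\ (\lambda+\rho,\theta)<\mathsf m r\}.$$
The tilting modules at $t=\zeta_r$, modulo negligible morphisms, form a modular category $\Cat_r$ with simple objects indexed by $C_r$, \cite{AP95, BK01}. It is unitary, \cite{We98}. We write $\tau_r(M,\Gamma)$ for the corresponding invariant of a $\Cat_r$-colored graph $\Gamma$ in a closed manifold $M$. The symmetric matrix
$$s_{\lambda\mu}=\sum_{w\in W}\sgn(w)\,\zeta_r^{2D(w(\lambda+\rho),\,\mu+\rho)},\qquad \lambda,\mu\in C_r,$$
is a non-zero multiple of a unitary matrix, and $s_{0\mu}\neq0$, \cite{BK01}, Section 3.3.

Let $G$ be the compact simply connected group of $\g$, with irreducible characters $\chi_\lambda$. Let $h_\mu$ be the element of its maximal torus at which a weight $\nu$ takes the value $\exp(2\pi i(\nu,\mu+\rho)/\mathsf m r)$. Then $s_{\lambda\mu}/s_{0\mu}=\chi_\lambda(h_\mu)$. The point $(\mu+\rho)/\mathsf m r$ lies in the fundamental alcove, whose closure is homeomorphic to the space of conjugacy classes of $G$. Hence the class of $h_\mu$ is close to $1$ if and only if $(\mu+\rho)/r$ is close to $0$.

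For tuples of weights, $\lambda+\rho$ and $h_\mu$ are taken componentwise, and $s_{\lambda\mu}$ and $\chi_\lambda$ denote the products over the components.

\subsubsection{}\label{tqft}
Let $M$ be closed and connected, with a Heegaard splitting $M=H\cup H'$ of genus $g\geq2$. Let $m_1,\dots,m_g\subset\partial H$ be disjoint curves bounding discs that cut $H'$ into a ball. Pushing them into $H$, with the framing given by $\partial H$, we get a link $m$. Embed $H$ in $S^3$ in the standard way, and let $O\subset S^3\setminus H$ be the $0$-framed unlink whose $i$-th component encircles the $i$-th handle. For $\lambda,\nu\in C_r^g$ we write $m(\lambda)$ and $O(\nu)$ for the colored links.

A \emph{rose of color} $c\in\Lambda_+^g$ is a graph in $H'$ with one coupon and $g$ loops, placed along a spine of $H'$. Its $i$-th loop has color $c_i$ and passes once through the disc bounded by $m_i$.

We need the following facts about the unitary topological field theory of $\Cat_r$; see \cite{Tu94}, Chapter IV.

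\smallskip
\noindent (T1) A $\Cat_r$-colored graph $\Gamma\subset H$ defines a vector $[\Gamma]$ in a finite dimensional Hilbert space $\HH_r$, and these vectors span $\HH_r$. We scale the inner product $(\ |\ )$ so that $v=[\emptyset]$ is a unit vector. A graph $\Gamma'\subset H'$ defines the linear functional $[\Gamma]\mapsto\tau_r(M,\Gamma\cup\Gamma')$. Likewise, evaluation of $\Gamma\cup O(\nu)$ in $S^3$ defines a functional $u_\nu$.

\smallskip
\noindent (T2) The number $([\Gamma]\,|\,v)$ is obtained by inserting the projection onto the invariants in each handle of $H$, and evaluating the resulting graph in a ball. The functional $\sum_{\nu\in C_r^g}s_{\nu0}\,u_\nu$ is a non-zero multiple of $(\ \cdot\ |\,v)$.

\smallskip
\noindent (T3) There is an orthogonal decomposition $\HH_r=\bigoplus_{c\in C_r^g}\HH_r(c)$, with projections $\Pi_c$, such that, for a suitable orientation of $m$,
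\begin{equation}\label{curve}
[m(\lambda)]=\sum_{c\in C_r^g}\overline{\chi_\lambda(h_c)}\;\Pi_cv .
\end{equation}
The functionals of the roses of color $c$ span the dual of $\HH_r(c)$ and vanish on the other summands.

\subsubsection{}
Let $L\subset S^3$ be a framed oriented link with $p$ components. Its colored Jones function $J_L:\Lambda^p\to\A$ is the function that is anti-invariant under $W$ in each variable and whose value at $\lambda+\rho$, for $\lambda\in\Lambda_+^p$, is the invariant of $L$ colored by $\lambda$. Let $J_{L,r}$ be its specialization at $t=\zeta_r$.

Let $\Lambda_l$ be the lattice spanned by the long roots. By the symmetry principle, \cite{Le00, AP95}, $J_{L,r}$ is anti-invariant in each variable under the affine Weyl group $W\ltimes r\Lambda_l$. The set $C_r+\rho$ represents the orbits of this group that do not meet its walls.

\subsubsection{}\label{torus}
Put $\LL=\Lambda^p$, and let $d$ be its rank. We give $\LL$ the integral form $\langle a,b\rangle=2D\sum_i(a_i,b_i)$ and the norm $|a|=\langle a,a\rangle^{1/2}$. On functions from $\LL$ to an $\A$-module we have the operators
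$$(X^af)(k)=t^{\langle a,k\rangle}f(k),\qquad (Y^af)(k)=f(k+a),\qquad a\in\LL .$$
They satisfy $Y^aX^b=t^{\langle a,b\rangle}X^bY^a$. Let $\T$ be the quantum torus over $\F$ with this relation and with basis $X^bY^a$. Let $\T_\A$ be the $\A$-span of the basis, and $\T_n$ the $\F$-span of the basis elements with $|a|,|b|\leq n$. A left ideal $I\subset\T$ is \emph{holonomic} if
$$\dim_\F\ \T_n/(\T_n\cap I)=O(n^d).$$
The annihilator of $J_L$ is holonomic. For $\g\neq G_2$ this is the theorem of \cite{GL05}; Lemma \ref{holonomic} gives a proof in all types.

For a function $f:\LL/r\Lambda_l^p\to\C$, on which we let $t$ act by $\zeta_r$, put
$$\widehat f(k)=\sum_{n\in\LL/r\Lambda_l^p}\zeta_r^{\langle n,k\rangle}f(n).$$
This is well defined because $(\Lambda_l,\Lambda)\subset\mathsf m\Z$. We have $\widehat{Pf}=\mathcal F(P)\widehat f$ for $P\in\T_\A$, where $\mathcal F$ is the automorphism $X^a\mapsto Y^a$, $Y^a\mapsto X^{-a}$. It is independent of $r$ and preserves $\T_\A$ and each $\T_n$. Thus \emph{a single holonomic ideal has its integral part killing $\widehat J_{L,r}$ for all $r$.} The same holds if we transform in only some of the $p$ variables.

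\section{Skein modules and their values at roots of unity.}

\subsection{{}}
We begin with the map $\ev$ that links generic $t$ to the roots of unity.

\subsubsection{}\label{specialize}
Fix bases of the Weyl lattices in the modules $V_\lambda$. A morphism between tensor products of the $V_\lambda$ and their duals is then a matrix over $\F$. For large $r$ it has no pole at $\zeta_r$, all the highest weights involved lie in $C_r$, and its value is a morphism of $\Cat_r$. Any finite set of identities between such morphisms persists for large $r$.

In particular this applies to the decomposition of a fixed tensor product $V$ into simple modules. So, for large $r$, a basis of $\Hom(\mathbf 1,V)$ specializes to a basis of the corresponding space in $\Cat_r$, and the projection onto the invariants specializes to the projection onto the invariants.

This projection is also regular at $t=1$, where it becomes the average over $G$. Indeed, over the local ring at $t=1$ the invariants of $V$ and of $V^*$ are saturated submodules of the classical rank, so they reduce to the classical invariants. The pairing between them is therefore perfect, and the projection is built from the inverse of this pairing.

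\subsubsection{}
Let $\GG$ be the space of complex sequences $(x_r)$ modulo those that are eventually zero. It is an $\F$-vector space, with $f\cdot(x_r)=(f(\zeta_r)x_r)$. Let $M$ be closed. By Section \ref{specialize}, $\tau_r(M,\Gamma)$ is defined for a given graph $\Gamma$ once $r$ is large, and a given skein relation is respected once $r$ is large. We obtain an $\F$-linear map
$$\ev:\Sk(M)\to\GG,\qquad \Gamma\mapsto(\tau_r(M,\Gamma))_r .$$
For $\mathfrak{sl}_2$ this is the construction of \cite{GM19}.

\subsection{{}}
We now treat the roots of unity, and then descend to generic $t$.

\subsubsection{}\label{main}
\Theorem \emph{Let $M$ be a closed connected oriented $3$-manifold. There is a finite set $\mathcal R$ of graphs in $M$ such that, for every sufficiently large $r$, some $\Gamma\in\mathcal R$ has $\tau_r(M,\Gamma)\neq0$.}

\begin{proof}
We keep the notation of Section \ref{tqft}, and put $p_r(c)=\|\Pi_cv\|^2$ for $c\in C_r^g$. These numbers are non-negative and their sum is $1$.

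\medskip
\noindent\emph{Step a) Let $\delta>0$. For all large $r$ there is a $c\in C_r^g$ with $p_r(c)>0$ and $|c+\rho|\leq\delta r$.}
Let $\Omega$ be the compact space of conjugacy classes of $G^g$. Let $\mu_r$ be the probability measure on $\Omega$ that gives mass $p_r(c)$ to the class of $h_c^{-1}$. Fix $\lambda\in\Lambda_+^g$. For large $r$, formula \eqref{curve} gives
$$\int_\Omega\chi_\lambda\,d\mu_r=([m(\lambda)]\,|\,v).$$
Insert the generic projection onto the invariants in each handle of $m(\lambda)$ and evaluate in a ball. This gives a rational function $R_\lambda\in\F$. By (T2) and Section \ref{specialize}, the integral equals $R_\lambda(\zeta_r)$ for large $r$, and $R_\lambda$ is regular at $t=1$. Since $\zeta_r\to1$, the integral tends to $R_\lambda(1)$.

At $t=1$ the braiding is the flip, the twist is trivial, and each projection is an average over $G$. Let $w_i$ be the word in the free group $\pi_1(H)$ that represents $m_i$. Then
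$$R_\lambda(1)=\int_{G^g}\prod_{i=1}^g\chi_{\lambda_i}\big(w_i(x)\big)\,dx ,$$
where $dx$ is Haar measure. The $\chi_\lambda$ span a dense subspace of the continuous functions on $\Omega$. Hence $\mu_r$ converges weakly to the image $\mu$ of Haar measure under $x\mapsto(w_1(x),\dots,w_g(x))$.

This map is continuous and sends $1$ to $1$. So every open neighbourhood $U$ of $1\in\Omega$ has $\mu(U)>0$, and therefore $\mu_r(U)>0$ for large $r$. By Section \ref{level}, if $U$ is small enough then $h_c^{-1}\in U$ forces $|c+\rho|\leq\delta r$.

\medskip
\noindent\emph{Step b) Let $L=O\cup m$ and $\Phi_r=\widehat J_{L,r}$, a function on $\LL=\Lambda^g\times\Lambda^g$. Let $j,c\in C_r^g$. If $p_r(c)=0$ then $\Phi_r(j+\rho,c+\rho)=0$. If $p_r(c)>0$ then $\Phi_r(\rho,c+\rho)\neq0$.}
For $\nu,\lambda\in C_r^g$ we have $J_{L,r}(\nu+\rho,\lambda+\rho)=u_\nu([m(\lambda)])$. Collect the terms of the Fourier sum into orbits of $W^{2g}$. By the symmetry principle this gives
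$$\Phi_r(j+\rho,c+\rho)=\sum_{\nu,\lambda\in C_r^g}s_{\nu j}\,s_{\lambda c}\;u_\nu([m(\lambda)]).$$
By \eqref{curve} and the orthogonality of the columns of $s$, we have $\sum_\lambda s_{\lambda c}[m(\lambda)]=\kappa_c\,\Pi_cv$ for a scalar $\kappa_c\neq0$. Thus
$$\Phi_r(j+\rho,c+\rho)=\kappa_c\sum_{\nu}s_{\nu j}\,u_\nu(\Pi_cv).$$
This vanishes if $\Pi_cv=0$. For $j=0$ it is, by (T2), a non-zero multiple of $(\Pi_cv\,|\,v)=p_r(c)$.

\medskip
\noindent\emph{Step c) There are $R,\delta>0$ with the following property for all large $r$. If $\Phi_r(k)=0$ for all $|k|\leq R$, then $\Phi_r(k)=0$ for all $|k|\leq\delta r$.}
By Section \ref{torus} there is a holonomic ideal $I$, independent of $r$, such that $I\cap\T_\A$ kills $\Phi_r$. Apply Lemma \ref{reduction} to $I$. We get $R_0$, $\eta$ and a finite set of pairs $(b,w)$. By Lemma \ref{lang} there are $n_0,\delta_0>0$ such that, for each of these $b$ and all large $r$,
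$$b(\zeta_r,\zeta_r^{\,n})\neq0\qquad\hbox{whenever } n_0\leq n\leq\delta_0r .$$
Put $R=\max(R_0,n_0/\eta)$ and $\delta=\delta_0/\max|w|$.

Let $R<|k|\leq\delta r$, and let $(b,w)$ be the pair attached to $k$ by Lemma \ref{reduction}. Then $n=\langle w,k\rangle$ lies between $n_0$ and $\delta_0r$, so $b(\zeta_r,\zeta_r^{\,n})\neq0$. The lemma now says that $\Phi_r(k)$ is a linear combination of values $\Phi_r(k')$ with $|k'|<|k|$. The claim follows by induction on the integer $|k|^2$.

\medskip
\noindent\emph{Step d) Construction of $\mathcal R$.}
Take $R$ and $\delta$ from Step c), and let $r$ be large. Step a), applied to $\delta/2$, and Step b) give a point $k=(\rho,c+\rho)$ with $|k|\leq\delta r$ and $\Phi_r(k)\neq0$. By Step c) there is a $k'$ with $|k'|\leq R$ and $\Phi_r(k')\neq0$.

The function $\Phi_r$ is anti-invariant under $W^{2g}$, so we may take $k'=(j+\rho,c'+\rho)$ with $j$ and $c'$ dominant. They lie in $C_r^g$ because $r$ is large. Step b) gives $\Pi_{c'}v\neq0$. By (T3), some $\Cat_r$-colored rose $\Gamma$ of color $c'$ has $\tau_r(M,\Gamma)\neq0$.

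There are finitely many $c'\in\Lambda_+^g$ with $|c'+\rho|\leq R$. For each of them choose a basis over $\F$ of the space of colorings of the coupon, and let $\mathcal R$ be the resulting finite set of roses. For large $r$ these bases specialize to bases, by Section \ref{specialize}. So $\Gamma$ can be taken in $\mathcal R$.
\end{proof}

\subsubsection{}\label{generic}
\Coro \emph{$\Sk(M)\neq0$ for every compact oriented $3$-manifold $M$ and every simple Lie algebra $\g$. If $M$ is closed and connected, then $\ev\neq0$.}

\begin{proof}
Let $M$ be closed and connected. Since $\mathcal R$ is finite, one of its members has a non-zero invariant for infinitely many $r$. Its image under $\ev$ is then non-zero.

If $M$ is connected and has boundary, glue in handlebodies to get a closed manifold $M'$. Every graph in $M'$ can be isotoped off the spines of these handlebodies, so $\Sk(M)\to\Sk(M')$ is surjective. Finally, the skein module of a disjoint union is the tensor product of those of its components.
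\end{proof}

\subsubsection{}
\Rem One cannot always take $\mathcal R=\{\emptyset\}$ in Theorem \ref{main}. For $\mathfrak{sl}_2$ we have $\tau_r(\mathbb{RP}^3,\emptyset)=0$ at all odd $r$, \cite{KM91}. Our argument does not decide whether the empty graph is always non-zero in $\Sk(M)$.

\section{Applications to the Kauffman bracket}\label{applications}

\subsection{{}}
Throughout this section $\g=\mathfrak{sl}_2$, $D=2$ and $A=t$.

\subsubsection{}\label{kauffman}
Let $\KB(M)$ be the Kauffman bracket skein module over $\A$. A spin structure on $M$ gives an isomorphism $\KB(M)\otimes_\A\F\cong\Sk(M)$. It sends a framed link to the same link colored by the two-dimensional module, multiplied by a sign for each component; see \cite{Ba99, GJS23}. The signs account for the difference between the two ribbon structures.

\medskip
\noindent\Coro \emph{Every compact oriented $3$-manifold contains a framed link that is not torsion in the Kauffman bracket skein module. If $M$ is closed and connected, there is a finite set of framed links in $M$ whose $SU(2)$ invariants do not all vanish at any large level.}

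\begin{proof}
Links span $\Sk(M)$, so the first claim is Corollary \ref{generic}. For the second, write each member of $\mathcal R$ as an $\F$-linear combination of links and apply $\ev$.
\end{proof}

\subsubsection{}\label{complex}
For $a\in\C^*$ put $\KB_a(M)=\KB(M)/(t-a)\KB(M)$. As $\KB(M)$ need not be finitely generated, its non-vanishing over $\F$ does not formally imply that of $\KB_a(M)$. The recurrences supply the missing finiteness.

\medskip
\noindent\Coro \emph{Let $M$ be compact and oriented. Among the $a\in\C^*$ that are not roots of unity, all but finitely many satisfy $\KB_a(M)\neq0$.}

\begin{proof}
As in Corollary \ref{generic} we may assume that $M$ is closed and connected.

\medskip
\noindent\emph{Step a) There is a framed link $\Gamma\subset M$ whose cablings span $\KB(M)$.}
The argument is that of \cite{AF17}. The map $\KB(H)\to\KB(M)$ is surjective. Write $H=S\times[0,1]$, where the surface $S$ is a thickened trivalent graph. The multicurves in $S$ span $\KB(H)$. Counting strands along the bands identifies them with the elements of a finitely generated monoid.

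When one multicurve is stacked on another, all crossings can be placed in the bands, where they form braids. Resolving them gives a power of $A$ times the multicurve that is the sum in the monoid, plus multicurves with fewer strands. By induction on the number of strands, the ordered monomials in generators $\gamma_1,\dots,\gamma_n$ of the monoid span $\KB(H)$. Let $\Gamma$ consist of the $\gamma_i$ placed at successive heights.

\medskip
\noindent\emph{Step b) The image $\mathcal W$ of $\KB(M)$ in $\GG$ is spanned over $\A$ by the values of a function $\Phi:\LL\to\GG$ that is killed by $I\cap\T_\A$, for a holonomic ideal $I$.}
Present $M$ by surgery on a link $L\subset S^3$ disjoint from $\Gamma$, and let $L'$ consist of one meridian of each component of $L$. Let $\Phi_r$ be the Fourier transform of $J_{L\cup\Gamma,r}$ in the variables belonging to $L$. For dominant $j,c$ and large $r$, the surgery formula gives
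$$\Phi_r(j+\rho,c+\rho)=\kappa_r\,\tau_r\big(M,L'(j)\cup\Gamma(c)\big),$$
where $\kappa_r\neq0$ does not depend on $j$ and $c$. Put $\Phi=(\Phi_r/\kappa_r)_r$.

Up to sign, coloring a component by a simple module amounts to cabling it with a Chebyshev polynomial. So the values of $\Phi$ lie in $\mathcal W$, and by Step a) those with $j=0$ span it. The ideal $I$ is given by Section \ref{torus}.

\medskip
\noindent\emph{Step c) Conclusion.}
Apply Lemma \ref{reduction} to $I$. Discard the finitely many $a$ for which one of the polynomials $b(a,z)$ is identically zero. If $a$ remains and is not a root of unity, then $b(a,a^n)\neq0$ for all large $n$, since the powers of $a$ are distinct. So $b(t,t^n)$ is a unit in the local ring $\A_{(t-a)}$ for all large $n$, and the lemma shows that $\mathcal W_{(t-a)}$ is finitely generated.

By Corollary \ref{generic}, $\mathcal W$ is a non-zero submodule of an $\F$-vector space, so $\mathcal W_{(t-a)}\neq0$. Nakayama's lemma gives $\mathcal W/(t-a)\mathcal W\neq0$. This is a quotient of $\KB_a(M)$.
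\end{proof}

\section{Appendix}

\subsection{{}}
It remains to prove the statements about recurrences that were used above.

\subsubsection{}\label{holonomic}
\Lemma \emph{For every $\g$ and every link $L\subset S^3$, the annihilator of $J_L$ is holonomic.}

\begin{proof}
Call $f:\Z^e\to\F$ holonomic if the functions $k\mapsto t^{a\cdot k}f(k+b)$ with $|a|,|b|\leq n$ span a space of dimension $O(n^e)$. It suffices to show that $J_L$ is holonomic in this sense.

By \cite{GL16}, holonomic functions are closed under sums, products and affine substitutions. They are also closed under summation over a variable, provided that each sum has finitely many non-zero terms. The following functions are holonomic: powers of $t$ with quadratic exponent, $n\mapsto c^n$ for $c\in\F^*$, the indicator function of $n\geq0$, Gaussian binomials, and quantum factorials and their inverses (extended by zero to $n<0$).

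We follow \cite{GL05}, but replace their commutation formulas for root vectors, which exclude $G_2$, by formulas in the Chevalley generators. A \emph{word} is a product, in a fixed pattern, of elements $E_i^{(a)}$, $F_i^{(a)}$ and $K_\mu$, where each $a$ and $\mu$ is an affine function of some integer variables. It is zero if some $a$ is negative. A family $u(n)\in U_q(\g)$ is \emph{tame} if it is a finite sum of families $\sum_kc(n,k)Z(n,k)$, where $Z$ is a word and $c$ is holonomic with finite support in $k$ for each $n$. Products of tame families are tame.

\smallskip
\textbf{i)} Lusztig's braid operators send $E_j^{(a)}$ and $F_j^{(a)}$ to tame families, by the explicit formulas in \cite{Lu93}, 37.1.3. So they preserve tameness. Hence the PBW monomials $E(n)$ and $F(n)$ in divided powers of root vectors are tame, for either order of the factors.

\smallskip
\textbf{ii)} Let $M_\lambda$ be the Verma module with highest weight vector $v_\lambda$. If $u$ is tame, then $u(n)v_\lambda=u'(n,\lambda)v_\lambda$ for a tame family $u'$ whose words contain only $F$'s. To see this, move each $E_i^{(a)}$ to the right. It commutes with $F_j$ for $j\neq i$, and on a vector of weight $\mu$ we have
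$$E_i^{(a)}F_i^{(b)}=\sum_{e\geq0}\begin{bmatrix}a-b+(\mu,\alpha_i^\vee)\\ e\end{bmatrix}_iF_i^{(b-e)}E_i^{(a-e)} .$$
In particular $F(n)$ is a tame family of words in the $F$'s alone. By symmetry $E(n)$ is one in the $E$'s alone.

\smallskip
\textbf{iii)} Consider the Hopf pairing of $E_{i_1}^{(a_1)}E_{i_2}^{(a_2)}\cdots$ with $F_{j_1}^{(b_1)}F_{j_2}^{(b_2)}\cdots$. By the coproduct formula for divided powers it is a sum over the matrices $(e_{\alpha\beta})$ of non-negative integers with row sums $a_\alpha$ and column sums $b_\beta$. Each term is a power of $t$ with quadratic exponent, times the product of the pairings of $E_{i_\alpha}^{(e_{\alpha\beta})}$ with $F_{j_\beta}^{(e_{\alpha\beta})}$. So the pairing is holonomic in $(a,b)$.

The PBW monomials are orthogonal for this pairing, and the pairing of $E(n)$ with $F(n)$ is a product of exponentials, quadratic powers of $t$ and inverse factorials, \cite{Ja96}, 8.29. Its inverse is thus holonomic too. Together with \textbf{ii)}, this shows that the matrix entries of a tame family $u$ on $M_\lambda$, in the basis $F(k)v_\lambda$, are holonomic in all the variables. So is the sum $\vartheta(n,\lambda,\mu)$ of the diagonal entries in weight $\mu$. Therefore
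$$\vartheta_u(n,\lambda,\mu):=\sum_{w\in W}\sgn(w)\,\vartheta(n,w\lambda-\rho,\mu)$$
is holonomic. It is anti-invariant in $\lambda$. For $\lambda\in\Lambda_++\rho$ it is the corresponding sum of diagonal entries for $V_{\lambda-\rho}$, by Weyl's formula in the Grothendieck group of category $\mathcal O$.

\smallskip
\textbf{iv)} Write $L$ as the closure of a braid; a change of framing only multiplies $J_L$ by a quadratic power of $t$. On vectors of weights $\mu,\mu'$, the braiding and its inverse are composed of the flip, a scalar $q^{\pm(\mu,\mu')}$, and a sum $\sum_nc(n)F(n)\otimes E(n)$, with $c$ holonomic and with a suitable order of the factors, \cite{Ja96}, 8.30. Expand the quantum trace of the braid. This expresses $J_L(\lambda_1,\dots,\lambda_p)$ as a sum over one multi-index for each crossing and one weight $\mu_i$ for each component. All other weights along the strands are affine in these variables.

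The summand is thus a holonomic function times $\prod_i\vartheta_{u_i}(n,\lambda_i,\mu_i)$, where $u_i$ is the product of the PBW monomials and pivotal elements met along the $i$-th component. For fixed $\lambda$ only finitely many summands are non-zero, because the modules are finite dimensional. Hence $J_L$ is holonomic.
\end{proof}

\subsubsection{}\label{bfunction}
\Lemma \emph{Let $I\subset\T$ be holonomic and let $0\neq x\in\LL\otimes\mathbb R$. There are $w\in\LL$ with $\langle w,x\rangle>0$ and $0\neq b(t,z)\in\A[z]$ such that $I\cap\T_\A$ contains an element}
$$b(t,X^w)+\sum_{\langle x,a\rangle<0}c_aY^a ,$$
\emph{where the sum is finite and each $c_a$ is an $\A$-linear combination of the $X$'s.}

\begin{proof}
Grade $\T$ by giving $X^bY^a$ the degree $\langle x,a\rangle$. Let $\ini(P)$ be the top homogeneous component of $P$, and let $I_x$ be the span of the $\ini(P)$ for $P\in I$. This is a graded left ideal, and each of its non-zero homogeneous elements is of the form $\ini(P)$ with $P\in I$. The top components of the elements of $I\cap\T_n$ span a subspace of $I_x\cap\T_n$ of dimension $\dim(I\cap\T_n)$. So $I_x$ is holonomic. Put $N=\T/I_x$, with generator $e$, and put $N_n=\T_ne$. Then $\dim N_n=O(n^d)$.

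Let $\LL_x=\{a\in\LL;\ \langle x,a\rangle=0\}$. The vectors of $\LL$ orthogonal to $\LL_x$ span a real subspace that contains $x$, so one of them, $w$, has $\langle w,x\rangle>0$. For homogeneous $P$, the product $PX^w$ is a scalar multiple of $X^wP$. Hence right multiplication by $X^w$ defines a $\T$-linear endomorphism $\sigma$ of $N$, and $\sigma N_n\subset N_{n+|w|}$.

We claim that $f(\sigma)e=0$ for some $0\neq f\in\F[z]$; the argument is the usual one for Bernstein's inequality. Suppose not. Consider the formal sums
$$P=\sum_Z Z\,f_Z(\sigma),$$
where $Z$ runs over the basis monomials in $\T_n$ and $\deg f_Z\leq n$. They form a space whose dimension is at least a positive constant times $n^{2d+1}$.

Choose a basis $a_1,\dots,a_d$ of $\LL$. The monomials $Z$ are joint eigenvectors for conjugation by the $X^{a_i}$ and $Y^{a_i}$. Their systems of eigenvalues are distinct, and each of these $2d$ conjugations has $O(n)$ eigenvalues on $\T_n$. By Lagrange interpolation, each term $Zf_Z(\sigma)$ is a linear combination of conjugates of $P$ by monomials in $\T_{Cn}$, for a constant $C$. So if $P$ kills $N_{Cn}$, then $Zf_Z(\sigma)e=0$ for all $Z$. As $Z$ is invertible, all $f_Z$ then vanish.

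Our space therefore embeds in $\Hom_\F(N_{Cn},N_{C'n})$ for a constant $C'$. The latter has dimension $O(n^{2d})$. This contradiction proves the claim.

Thus $f(X^w)$ is a non-zero element of $I_x$ of degree $0$, so it equals $\ini(P)$ for some $P\in I$. Clearing the denominators of $P$ gives the required element.
\end{proof}

\subsubsection{}\label{reduction}
\Lemma \emph{Let $I\subset\T$ be holonomic. There are $R_0,\eta>0$ and a finite set of pairs $(b,w)$, with $0\neq b\in\A[z]$ and $0\neq w\in\LL$, with the following property. To each $k\in\LL$ with $|k|>R_0$ one can attach one of these pairs, so that $\langle w,k\rangle\geq\eta|k|$ and}
$$b\big(t,t^{\langle w,k\rangle}\big)\,\phi(k)\ \in\ \sum_{|k'|<|k|}\A\,\phi(k')$$
\emph{for every function $\phi$, from $\LL$ to an $\A$-module, that is killed by $I\cap\T_\A$.}

\begin{proof}
For each unit vector $x$ take the element given by Lemma \ref{bfunction}. Only finitely many $a$ occur in it. So there are $\eta_x>0$ and a neighbourhood $U_x$ of $x$ in the unit sphere such that $\langle y,w\rangle\geq\eta_x$ and $\langle y,a\rangle\leq-\eta_x$ for all $y\in U_x$ and all these $a$. Cover the sphere by finitely many $U_x$, and let $\eta$ be the least of the corresponding $\eta_x$.

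If $k/|k|\in U_x$, then $\langle w,k\rangle\geq\eta|k|$ and
$$|k+a|^2\leq|k|^2-2\eta|k|+|a|^2 .$$
The right side is less than $|k|^2$ once $|k|$ exceeds a constant $R_0$. Now apply the element belonging to $x$ to $\phi$ and evaluate at $k$.
\end{proof}

\subsubsection{}\label{lang}
\Lemma \emph{Let $0\neq b\in\A[z]$. There are $n_0,\delta_0>0$ such that $b(\zeta_r,\zeta_r^{\,n})\neq0$ for all large $r$ and all integers $n$ with $n_0\leq n\leq\delta_0r$.}

\begin{proof}
By the theorem of Ihara, Serre and Tate, \cite{La65}, an irreducible curve in $(\C^*)^2$ with infinitely many torsion points is a translate of a subtorus by a torsion point. Hence the torsion points of $\{b=0\}$ lie in finitely many subgroups $\{t^\alpha z^\beta=1\}$ with $(\alpha,\beta)\neq(0,0)$.

If $(\zeta_r,\zeta_r^{\,n})$ lies in such a subgroup, then the order $2D\mathsf m r$ of $\zeta_r$ divides $\alpha+\beta n$. Take $n_0>\max|\alpha|$, so that $\alpha+\beta n\neq0$ for $n\geq n_0$. Take $\delta_0$ with $\delta_0\max|\beta|\leq1$. Then $0<|\alpha+\beta n|<2r$ for $n_0\leq n\leq\delta_0r$ and large $r$, so the divisibility is impossible.
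\end{proof}

\begin{thebibliography}{DKS25}

\bibitem[AF17]{AF17} N. Abdiel, C. Frohman, \emph{The localized skein algebra is Frobenius}, Algebr. Geom. Topol. 17 (2017).

\bibitem[AP95]{AP95} H. H. Andersen, J. Paradowski, \emph{Fusion categories arising from semisimple Lie algebras}, Comm. Math. Phys. 169 (1995).

\bibitem[BK11]{BK11} E. Backelin, K. Kremnizer, \emph{Global quantum differential operators on quantum flag manifolds, theorems of Duflo and Kostant}, arXiv preprint (2011).

\bibitem[BK01]{BK01} B. Bakalov, A. Kirillov Jr., \emph{Lectures on tensor categories and modular functors}, Amer. Math. Soc. (2001).

\bibitem[Ba99]{Ba99} J. W. Barrett, \emph{Skein spaces and spin structures}, Math. Proc. Cambridge Philos. Soc. 126 (1999).

\bibitem[BD25]{BD25} G. Belletti, R. Detcherry, \emph{An effective proof of finiteness for Kauffman bracket skein modules}, arXiv preprint (2025).

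\bibitem[BFK03]{BFK03} D. Bullock, C. Frohman, J. Kania-Bartoszy\'nska, \emph{The Yang--Mills measure in the Kauffman bracket skein module}, Comment. Math. Helv. 78 (2003).

\bibitem[DKS25]{DKS25} R. Detcherry, E. Kalfagianni, A. Sikora, \emph{Kauffman bracket skein modules of small $3$-manifolds}, Adv. Math. (2025).

\bibitem[GL05]{GL05} S. Garoufalidis, T. T. Q. L\^e, \emph{The colored Jones function is $q$-holonomic}, Geom. Topol. 9 (2005).

\bibitem[GL16]{GL16} S. Garoufalidis, T. T. Q. L\^e, \emph{A survey of $q$-holonomic functions}, Enseign. Math. 62 (2016).

\bibitem[Gi18]{Gi18} P. Gilmer, \emph{On the Kauffman bracket skein module of the $3$-torus}, Indiana Univ. Math. J. 67 (2018).

\bibitem[GM19]{GM19} P. Gilmer, G. Masbaum, \emph{On the skein module of the product of a surface and a circle}, Proc. Amer. Math. Soc. 147 (2019).

\bibitem[GJS23]{GJS23} S. Gunningham, D. Jordan, P. Safronov, \emph{The finiteness conjecture for skein modules}, Invent. Math. 232 (2023).

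\bibitem[HP95]{HP95} J. Hoste, J. Przytycki, \emph{The Kauffman bracket skein module of $S^1\times S^2$}, Math. Z. 220 (1995).

\bibitem[Ja96]{Ja96} J. C. Jantzen, \emph{Lectures on quantum groups}, Amer. Math. Soc. (1996).

\bibitem[Ki23]{Ki23} P. Kinnear, \emph{Skein module dimensions of mapping tori of the $2$-torus}, arXiv preprint (2023).

\bibitem[KM91]{KM91} R. Kirby, P. Melvin, \emph{The $3$-manifold invariants of Witten and Reshetikhin--Turaev for $sl(2,\C)$}, Invent. Math. 105 (1991).

\bibitem[La65]{La65} S. Lang, \emph{Division points on curves}, Ann. Mat. Pura Appl. 70 (1965).

\bibitem[Le00]{Le00} T. T. Q. L\^e, \emph{Integrality and symmetry of quantum link invariants}, Duke Math. J. 102 (2000).

\bibitem[Lu93]{Lu93} G. Lusztig, \emph{Introduction to quantum groups}, Birkh\"auser (1993).

\bibitem[MN08]{MN08} J. March\'e, M. Narimannejad, \emph{Some asymptotics of topological quantum field theory via skein theory}, Duke Math. J. 141 (2008).

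\bibitem[Sa93]{Sa93} C. Sabbah, \emph{Syst\`emes holonomes d'\'equations aux $q$-diff\'erences}, in: $D$-modules and microlocal geometry (Lisbon, 1990), de Gruyter (1993).

\bibitem[Tu94]{Tu94} V. Turaev, \emph{Quantum invariants of knots and $3$-manifolds}, de Gruyter (1994).

\bibitem[We98]{We98} H. Wenzl, \emph{$C^*$ tensor categories from quantum groups}, J. Amer. Math. Soc. 11 (1998).

\end{thebibliography}
\end{document}
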